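\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setenumerate[0]{label={\rm(\roman*)},leftmargin=*}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{assumption}[proposition]{Assumption}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Out}{Out}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\p}{\mathfrak p}
\newcommand{\z}{\mathfrak z}
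\newcommand{\V}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Extremal elements in characteristic 3]{Extremal elements, sandwiches and simple Lie algebras of characteristic 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finite-dimensional Lie algebras over an algebraically closed field of characteristic $3$. We prove:
(1) Every non-zero Lie algebra has an extremal element;
(2) Every simple Lie algebra has an infinite automorphism group, as conjectured by Premet and Strade;
(3) The simple Lie algebras without sandwich elements are the classical ones, the $10$-dimensional algebras $L(\varepsilon)$ and $L(-1,-1)$, and Brown's $29$-dimensional algebra.

The last result is the characteristic $3$ counterpart of Kostrikin's conjecture, which Premet proved in 1986 in characteristic at least $5$. Our main tool is a descent procedure for derivations of cube zero.
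\end{abstract}

\maketitle

\begin{flushright}
\begin{minipage}{0.6\linewidth}\itshape\small
This is the main reason for us to impose the assumption that $p>3$.

\smallskip
\hfill\upshape --- A. Premet, on the classification of Lie algebras without sandwich elements \cite{Pre23}
\end{minipage}
\end{flushright}

\section*{Introduction}

In characteristic $p>0$, there are many simple Lie algebras that do not come from algebraic groups. Alekse\u{\i} Kostrikin proposed to detect them by their \emph{sandwich elements}, the elements $x\neq0$ with $[x,[x,L]]=0$. He conjectured that a finite-dimensional simple Lie algebra over an algebraically closed field is classical as soon as it has no such elements, provided that $p$ is not too small. After partial results, notably by Georgia Benkart \cite{Ben77}, Alexander Premet proved the conjecture for $p>5$ in \cite{Pre86a} and for $p=5$ in \cite{Pre86b}. The result became an ingredient of the classification of the simple Lie algebras of characteristic $p>3$; see \cite{PS06,Pre23}.

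At the heart of Premet's work is an existence theorem: for $p>3$, there is always an \emph{extremal element}, that is, an $x\neq0$ with $[x,[x,L]]\leq kx$. Arjeh Cohen, G\'abor Ivanyos and Dan Roozemond \cite{CIR08} later showed by elementary means, again for $p>3$, that a simple Lie algebra with one extremal element that is not a sandwich is generated by extremal elements, with a single exception. From that point on, geometric methods apply \cite{CSUW01,CI06,CF18}. Much of this geometric theory works in all characteristics. In particular, Tom De Medts and Jeroen Meulewaeter \cite{DMM} have parametrized large classes of these Lie algebras by cubic norm structures and quadrangular algebras, characteristics $2$ and $3$ included.

All of this presupposes that extremal elements exist, and to the best of our knowledge, their existence has remained open for $p=3$. A weaker statement appears in the survey by Premet and Helmut Strade \cite[\S6, Conjecture~1]{PS06}: the automorphism group of a simple Lie algebra should always be infinite. For $p=3$, there is no classification to appeal to. Moreover, Kostrikin's conjecture needs to be amended in this case, because of his own $10$-dimensional algebras $L(\varepsilon)$ \cite{Kos70}, their relative $L(-1,-1)$ \cite{KK95,BLW11}, and an algebra of dimension $29$ due to Gordon Brown \cite{Bro82}.

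\medskip

We settle these questions. In the following statements, $k$ is an algebraically closed field of characteristic $3$.

\begin{maintheorem}\label{main:A}
Every non-zero finite-dimensional Lie algebra over $k$ contains an extremal element.
\end{maintheorem}

\begin{maintheorem}\label{main:B}
The automorphism group of a finite-dimensional simple Lie algebra over $k$ contains a copy of the additive group of $k$. In particular, it is infinite.
\end{maintheorem}

\begin{maintheorem}\label{main:C}
A finite-dimensional simple Lie algebra over $k$ has no sandwich elements if and only if it is isomorphic to one of the following:
\begin{enumerate}
\item a classical simple Lie algebra, i.e., a Chevalley algebra of type other than $G_2$ modulo its center;
\item a Kostrikin algebra $L(\varepsilon)$ with $\varepsilon\in k^\times$, of dimension $10$;
\item the algebra $L(-1,-1)$, of dimension $10$;
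\item the Brown algebra of dimension $29$.
\end{enumerate}
\end{maintheorem}

Thus in every other simple Lie algebra of characteristic $3$, known or not, the sandwich elements span a non-zero nilpotent subalgebra invariant under all automorphisms. We make no claims about characteristic $2$.

For $p>3$, one can lower the nilpotency index of an element to $3$ by a lemma of Kostrikin \cite{Kos90}, once it is below $p$, and then use Jordan theory. For $p=3$, derivations $X$ with $X^3=0$ exist for trivial reasons, but the Jordan identities are lost, because they are obtained by dividing by $3$. We keep the classical starting point, the image of the last power of a nilpotent derivation, and we minimize the dimension of the subalgebra $X^2L$. Our Descent Theorem~\ref{th:descent} improves $X$ whenever $X^2L$ is nilpotent and $X$ is not yet extremal. Theorem~\ref{th:nilp} shows that $X^2L$ is indeed nilpotent for a minimal $X$, by induction applied to the centralizer of a toral element.

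The induction also needs the structure of the smaller simple algebras without sandwiches, so we determine this first, in Section~\ref{se:pure}. There we adapt the eigenspace decomposition of \cite{CI06,CIR08}. For Theorem~\ref{main:C}, but not for Theorems~\ref{main:A} and~\ref{main:B}, we use Brown's classification of Freudenthal triple systems \cite{Bro84}, in the form given by Alberto Elduque \cite{Eld06}. The proofs of the three theorems are completed in Section~\ref{se:end}.

\section{Preliminaries}

The field $k$ is algebraically closed of characteristic $3$, so $2=\frac12=-1$. All vector spaces are finite-dimensional over $k$.

\subsection{Lie algebras}
For elements $x,y,z,w$ of a Lie algebra $L$, or of $\Der L$, we write $X,Y,Z,W$ for the corresponding operators on $L$. We constantly use the rule
\[ X^2[u,v]=[X^2u,v]+2[Xu,Xv]+[u,X^2v]. \]

\begin{definition}
A non-zero $x\in L$ is \emph{extremal} if $X^2L\leq kx$. It is a \emph{sandwich} if $X^2=0$ and \emph{pure} otherwise. We call $L$ \emph{non-degenerate} if it has no sandwiches. Extremal elements $x,y$ form a \emph{hyperbolic pair} if $X^2y\neq0$. An \emph{abelian inner ideal} is a subspace $B$ with $[B,B]=0$ and $[B,[B,L]]\leq B$.
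\end{definition}

If $x$ is extremal, then $\lambda\mapsto\exp(\lambda x)=1+\lambda X+\frac12\lambda^2X^2$ is a homomorphism $k\to\Aut L$ \cite[Lemma~15]{CI06}. By the Engel--Jacobson theorem, a set of ad-nilpotent elements closed under brackets spans a nilpotent subalgebra. This applies to the sandwiches together with $0$ \cite[\S2.3]{PS06}.

If $L=L_{-1}\oplus L_0\oplus L_1$ is a $\mathbb Z/3$-grading, then $L_{-1}+[L_{-1},L_1]+L_1$ is an ideal. Hence
\begin{equation}\label{eq:gen}
L_0=[L_{-1},L_1]\quad\text{if $L$ is simple and $L\neq L_0$.}
\end{equation}

The algebra $\Der L$ is restricted, and we use the following facts from \cite[Chapter~2]{SF88}. A restricted subalgebra without non-zero elements of cube zero is a torus. The \emph{toral} elements ($h^3=h$) of a torus are an $\mathbb F_3$-form of it. The semisimple part $a_s$ of $a$ generates a torus contained in the span of $a,a^3,a^9,\dots$.

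\begin{lemma}\label{le:sq}
If $D\in\Der L$ and $D^2=0$, then $DL$ is an abelian inner ideal.
\end{lemma}
\begin{proof}
We have $2[Du,Dv]=D^2[u,v]=0$, and therefore $[Du,[Dv,w]]=D[u,[Dv,w]]$.
\end{proof}

\begin{lemma}\label{le:bezout}
Let $q,q'\colon E\to E$ be homogeneous quadratic maps, where $E\neq0$.
\begin{enumerate}
\item There is a $y\neq0$ with $q(y)\in ky$.
\item Suppose that $\dim E\geq2$, that $q(x)=0$ for some $x\neq0$, and that the derivative of $q$ at $x$ induces a bijection of $E/kx$. Then we can take $y\notin kx$ in {\rm(i)}.
\item Some non-trivial linear combination of $q$ and $q'$ vanishes at a non-zero vector.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n=\dim E$. The equation $q(y)=\tau y$ defines $n$ quadrics in $\mathbb P(E\oplus k)$. They meet in infinitely many points, or in $2^n$ points counted with multiplicity. The point $(0:1)$ is a simple point of the intersection, and so is $(x:0)$ in (ii). This gives (i) and (ii). For (iii), take a zero of the resultant of $\lambda q+\lambda'q'$, which is homogeneous of positive degree in $(\lambda,\lambda')$.
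\end{proof}

\subsection{Derivations of cube zero}

\begin{notation}\label{not:ACIK}
For $x$ in $L$ or $\Der L$ with $X^3=0$, we set
\[ A=A(x)=X^2L,\qquad C=\ker X,\qquad K=\ker X^2,\qquad I=XK=C\cap XL. \]
Thus $A\leq I\leq C\leq K$ and $XL\leq K$. Whenever a grading $L=\bigoplus L_\lambda$ has been fixed, we write $A_\lambda=A\cap L_\lambda$, and similarly for other subspaces.
\end{notation}

\begin{lemma}\label{le:basic}
\begin{enumerate}
\item The subalgebra $C$ stabilizes $A$, $I$, $K$ and $XL$, and $[I,I]\leq A$.
\item If $z\in A$, then $ZK\leq XL$. In particular, $Zw\in I$ if $w\in K$ and $[z,Xw]=0$.
\item If $h\in XL$ and $Xh=x$, then $\ad h$ stabilizes $A$, $I$, $C$ and $K$. It acts as $1$ on $I/A$ and as $0$ on $C/I$.
\item Let $L_\lambda$ be a generalized eigenspace of $\ad i$, with $i\in I$ and $\lambda\neq0$. Then $C_\lambda=A_\lambda$, so $L_\lambda$ is a free $k[X]/(X^3)$-module.
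\end{enumerate}
\end{lemma}
\begin{proof}
For (i), note that $\ad C$ commutes with $X$ and that $X^2[w,w']=2[Xw,Xw']$ for $w,w'\in K$. For (ii), use $[X^2u,w]=X([Xu,w]-[u,Xw])$. In (iii), we have $[\ad h,X]=-X$. Writing $h=Xu$, we get $X^2[u,w]=Xw-[h,Xw]$ for $w\in K$ and $[h,c]=X[u,c]$ for $c\in C$. Finally, (iv) holds because $(\ad i)^2C\leq A$.
\end{proof}

\subsection{Symplectic triple systems}
Let $U$ be a space with an alternating form $\la\cdot,\cdot\ra$. Set
\begin{gather*}
\Sigma(a,b,c)=\la a,b\ra c+\la b,c\ra a+\la c,a\ra b,\\
\psi(a,b)c=\la a,c\ra b+\la b,c\ra a,\qquad e_vc=\la v,c\ra v.
\end{gather*}
For a non-zero form, a \emph{symplectic triple system} on $U$ is a symmetric bilinear map $d\colon U\times U\to\mathfrak{sp}(U)$ such that each $d(a,b)$ is a derivation of the product $d(\cdot,\cdot)\cdot$ and
\begin{equation}\label{eq:sts}
d(a,b)c-d(a,c)b=-\Sigma(a,b,c).
\end{equation}
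It defines a $5$-graded Lie algebra $\g(U)=(\fsl_2\oplus d(U,U))\oplus(k^2\otimes U)$; see \cite[Theorem~2.9]{Eld06}.

\begin{proposition}[{\cite[Propositions 2.7, 2.12, 2.14 and Theorem 2.32]{Eld06}, \cite{Bro84}}]\label{pr:sts}
Let $(U,d)$ be a symplectic triple system with non-degenerate form.
\begin{enumerate}
\item Let $\dim U=2$. Then one of the following holds:
\begin{enumerate}[label={\rm(\alph*)}]
\item $d=0$;
\item there is a basis $v,a$ with $d(v,U)=0$ and $d(a,a)\in k^\times e_v$;
\item $d=-\varepsilon\psi$ with $\varepsilon\in k^\times$, and $\g(U)\cong L(\varepsilon)$.
\end{enumerate}
\item Let $\dim U\geq4$. Then $\g(U)$ is classical or is the Brown algebra, and in the latter case $d(U,U)\cong L(1)$. Unless $d=\psi$, there are $a,b\in U$ with $d(a,a)=d(b,b)=0$ and $\la a,b\ra=1$.
\end{enumerate}
\end{proposition}

The last assertion is read off from the models in \cite{Eld06}. In the matrix systems of its Theorem~2.21, take the two diagonal matrix units. In the $8$-dimensional system of its Proposition~2.14, take two non-orthogonal vectors $a_1\otimes s_2$ with $s_2$ nilpotent.

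We have $L(-1)\cong\mathfrak{sp}_4$. The algebra $L(-1,-1)$ is a simple filtered deformation of $\mathfrak{sp}_4$ that is not isomorphic to any $L(\varepsilon)$; see \cite{KK95} and \cite[\S\S1.1, 3.1]{BLW11}.

\subsection{The Lie algebra $\psl_3$}
Let $S=\psl_3$. We recall some facts, for which see \cite{Ste61} and \cite[Chapter~4]{EK13}. The algebra $S$ consists of the octonions of trace zero, under the commutator. We have $\Aut S=G_2(k)$, and $\Der S$ is the Lie algebra of $G_2$, in which $S$ is the ideal generated by the short root vectors. The special isogeny gives $\Out S\cong S$, and $\Aut S\to\Aut(\Out S)$ is surjective. The norm form $(\cdot,\cdot)$ is invariant, so the $2$-cocycles of $S$ are the forms $(Du,v)$ with $D\in\Der S$. This identifies $H^2(S,k)$ with $\Out S$ as a $\Der S$-module.

The non-zero ad-nilpotent elements of $S$ are the \emph{isotropic} vectors. They form the orbit of the short root vectors, and they are pure extremal. For such an $x$, the coroot gives a grading $S=S^{-2}\oplus\dots\oplus S^2$ with dimensions $1,2,1,2,1$, where $S^2=kx$ and $S^0=ke$ with $[e,x]=x$. Every non-isotropic vector is conjugate to a multiple of $e$.

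\begin{lemma}\label{le:psl}
For isotropic $x\in S$, let $\p(x)$ be the image in $\Out S$ of the stabilizer of $kx$ in $\Der S$.
\begin{enumerate}
\item Every proper subalgebra of $\Out S$ lies in some $\p(x)$.
\item The centralizer of a non-zero element of $\Out S$ lies in $\p(x)$ for all $kx$ in a closed subset of $\mathbb P(S)$ of positive dimension.
\item If all components of the class of a central extension of $S$ lie in $\p(x)$, then $x$ has an extremal lift to this extension.
\item Every isotropic element of $\Out S$ is the image of an extremal element of $\Der S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The subalgebras of $S$ correspond to the unital subalgebras of the octonions. The maximal ones among the latter have dimension $6$ \cite{Rac74}; they are the orthogonal complements of the planes with zero multiplication, and $G_2(k)$ permutes them transitively. Now $\p(x)$ contains the $5$-dimensional image of a parabolic subalgebra, and (i) follows.

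The centralizers of $x$ and $e$ in $S$ lie in each of the infinitely many $5$-dimensional subalgebras $kb+S^0+S^1+S^2$ with $0\neq b\in S^{-1}$. Transporting this to $\Out S$, we find infinitely many points $kx$ as in (ii). The condition on $kx$ is closed, so (ii) holds.

In (iii), we can choose cocycles $(Du,v)$ with $Dx\in kx$, and then $(Dx,[x,v])=0$ for all $v$. For (iv), use the long root vectors of $\Der S$ and their conjugates.
\end{proof}

\section{Pure extremal elements --- recovering a symplectic triple system}\label{se:pure}

In this section, we classify the non-degenerate simple Lie algebras that have an extremal element. A single such element gives only a $\mathbb Z/3$-grading, so we have to control the terms that obstruct a $5$-grading.

\begin{notation}\label{not:pure}
Let $L$ be simple and let $x\in L$ be pure extremal, so $A=kx$. Choose $y$ with $X^2y=x$, set $h=Xy$, and let $L_\lambda$ be the generalized eigenspaces of $\ad h$. Since $X$ lowers weights by $1$, we may take $y\in L_1$. Set $U=I_1$, $\dd=C_0$ and $a^-=[y,a]$ for $a\in U$. By Lemma~\ref{le:basic}(iii), we have $I=kx\oplus U$ and $C=I\oplus\dd$, and $h$ acts as $1$ on $U$ and as $0$ on $\dd$. Hence $Xa^-=a$, and
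\[ L_{-1}=kx\oplus U^-,\qquad L_0=kh\oplus\dd,\qquad L_1=U\oplus ky. \]
We write $ea=[e,a]$ for $e\in L_0$ and $a\in U$. For $a,b\in U$ and $e\in\dd$, we put
\begin{gather*}
[a,b]=\la a,b\ra x,\qquad [a^-,b]=d(a,b)+\la a,b\ra h,\\
[h,y]=y+a_0,\qquad [e,y]=\delta e,\qquad [y,a^-]=\Phi(a).
\end{gather*}
Applying $X$ shows that $d(a,b)\in\dd$ and $a_0,\delta e\in U$. The Jacobi identity then gives
\[ [e,a^-]=(ea)^-+\la\delta e,a\ra x,\quad [h,a^-]=-a^-+\la a_0,a\ra x,\quad \Phi(a)\in\la a_0,a\ra h+\dd, \]
and $\delta\colon\dd\to U$ is a $1$-cocycle. By \eqref{eq:gen}, $L$ is generated by $x$, $y$ and $U$.
\end{notation}

\begin{lemma}\label{le:ids}
The map $d$ is symmetric and satisfies \eqref{eq:sts}, and $\dd$ preserves $\la\cdot,\cdot\ra$ and $d$. Moreover, $\dd a_0=0$, $d(a_0,U)=0$, and for $a,b\in U$ and $e\in\dd$,
\begin{align}
[a^-,b^-]&=-\Phi(a)b-\delta d(a,b)-\la a,b\ra(y+a_0),\label{eq:E0}\\
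\Phi(a)a&=-\delta d(a,a),\label{eq:E1}\\
\Phi(ea)&=[e,\Phi(a)]+d(a,\delta e).\label{eq:E2}
\end{align}
\end{lemma}
\begin{proof}
Applying $Y$ to $[a,b]=\la a,b\ra x$ gives the symmetry of $d$, and applying $\ad c^-$ gives \eqref{eq:sts}. The invariance follows by applying $\ad e$ to the definitions of $\la\cdot,\cdot\ra$, $d$ and $a_0$. We get \eqref{eq:E0} by applying $Y$ to $[a^-,b]$, and \eqref{eq:E1} is its special case $a=b$. We get \eqref{eq:E2} by applying $\ad e$ to $[y,a^-]$. Finally, $Y^3$ is a derivation that preserves $L_1$ and maps $x$ to $a_0^-$. Applied to $[x,b]=0$, it gives $[a_0^-,b]\in XL_1=kh$, so $d(a_0,b)=0$.
\end{proof}

\begin{lemma}\label{le:null}
Let $0\neq a\in U$.
\begin{enumerate}
\item If $d(a,U)U=0$, then either the form is zero, or it is non-degenerate and $\dim U=2$.
\item If the form is non-degenerate and $\dd a=0$, then $d(a,U)U=0$.
\end{enumerate}
\end{lemma}
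\begin{proof}
In (i), \eqref{eq:sts} gives $d(b,c)a=\Sigma(b,a,c)$. One side is symmetric in $b,c$ and the other is alternating, so $\Sigma(b,a,c)=0$ for all $b,c$. This implies the claim. In (ii), $\la d(b,a)c,c'\ra=-\la\Sigma(b,a,c),c'\ra$ is both symmetric and alternating in $c,c'$.
\end{proof}

\begin{proposition}\label{pr:nondeg}
If $L$ is non-degenerate, then the form on $U$ is non-degenerate and $\dd$ acts faithfully on $U$. If $U=0$, then $L\cong\fsl_2$.
\end{proposition}
\begin{proof}
If the form is zero, then $U+U^-+\dd$ is stable under $x$, $y$ and $U$. It is thus a proper ideal, so it vanishes and $L\cong\fsl_2$.

Suppose that the form is non-zero with radical $R\neq0$. Then $a_0=0$ by Lemma~\ref{le:null}(i), so $\Phi(U)\leq\dd$. Consider the ideal $\dd_R=\{e\in\dd\mid eU\leq R\}$ of $\dd$, which contains $d(R,U)$ by \eqref{eq:sts}, and set
\[ R'=\{r\in R\mid\Phi(r)\in\dd_R\},\qquad \dd'=\{e\in\dd_R\mid\delta e\in R'\}. \]
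From \eqref{eq:E2}, we read off that
\begin{equation}\label{eq:R}
\dd R'+\dd_RR+\dd'U\leq R'\quad\text{and}\quad\Phi(r)r\in R'\text{ for all }r\in R.
\end{equation}
The derivation $Y^3$ kills $x$ and $y$, so it preserves $R'$. For $r\in R'$, we get $\delta\Phi(r)=-Y^3r\in R'$, so $\Phi(r)\in\dd'$. Linearizing \eqref{eq:E1} then gives $\delta d(r,b)=\Phi(r)b+\Phi(b)r\in R'$, so $d(r,b)\in\dd'$. Therefore $R'+(R')^-+\dd'$ is stable under $x$, $y$ and $U$. It is a proper ideal, so $R'=0$ and $\dd'=0$.

Now let $0\neq r\in R$. By \eqref{eq:E1} and \eqref{eq:R}, we have $d(r,r)\in\dd'=0$ and $d(b,r)r=0$. These two elements are the images of $y$ and $b^-$ under $(\ad r)^2$. This operator also kills $x$, $U$ and $L_0$, so $r$ is a sandwich. We conclude that $R=0$.

Let $N$ be the kernel of the action of $\dd$ on $U$. An element of $N\cap\ker\delta$ commutes with $x$, $y$ and $U$, so it is zero. In particular, $[N,N]=0$. For $n\in N$, we have $[n,L]\leq N+U+kx$, and this space is centralized by $n$. Hence $N=0$.
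\end{proof}

\begin{proposition}\label{pr:dim2}
Let $L$ be non-degenerate and $\dim U=2$. Then either $L\cong\psl_3$, or $d=-\varepsilon\psi$ with $\varepsilon\neq0$. Up to isomorphism, at most one such $L$ has no hyperbolic pair.
\end{proposition}
\begin{proof}
We go through the cases of Proposition~\ref{pr:sts}(i). Observe first that a linear map $\Psi\colon U\to\fsl(U)$ with $\Psi(a)a=0$ for all $a$ is zero, since $\la\Psi(a)b,c\ra$ is alternating in $a,b$ and symmetric in $b,c$.

Let $d=0$. If $a_0\neq0$, then $\dd a_0=0$ gives $\dd U\leq ka_0$, so $\Phi(a)a\equiv\la a_0,a\ra a$ modulo $ka_0$, contrary to \eqref{eq:E1}. Hence $a_0=0$, so $\Phi=0$ by our observation, and $\dd=0$ by \eqref{eq:gen}. All brackets are now determined, and they are those of $\psl_3$.

In cases (b) and (c), choose $v,a$ with $\la v,a\ra=1$ and put $e=e_v$. In case (b), we take $v$ with $d(v,U)=0$ and set $\varepsilon=0$. Then $\dd$ stabilizes $kv$, and it kills $d(a,a)a\in k^\times v$ because $3=0$. Hence $\dd=ke$. In case (c), $v\neq0$ is arbitrary, and $\dd=\fsl(U)$ has the basis $e$, $f=-e_a$, $t=[e,f]$. In both cases, $d(v,v)=\varepsilon e$.

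Let $\rho=\la v,\delta e\ra$ and $z=e+\lambda v-\lambda^2x$. Then $Z$ kills $x$, $v$ and $e$, and
\begin{gather*}
Za=v+\lambda x,\qquad Zh=-\lambda v-\lambda^2x,\qquad Zv^-=-\lambda\varepsilon e-\lambda^2v-\rho x,\\
Za^-\equiv v^--\lambda d(a,v)+\lambda h-\lambda^2a \pmod{kx},\qquad Zy=\delta e-\lambda v^--\lambda^2h.
\end{gather*}
In case (c), we also have $Zt=e-\lambda v$ and $Zf=t-\lambda a$. Since $Zd(a,v)=\varepsilon(e-\lambda v)$, we obtain, with $\kappa=\rho-(1+\varepsilon)\lambda^3$,
\[ Z^2a^-=\lambda\varepsilon z-\kappa x,\qquad Z^2y=\lambda^2\varepsilon z+\kappa(v-\lambda x),\qquad Z^2f=z\ \text{ in case (c)}, \]
and $Z^2$ kills the other basis vectors. If $\varepsilon\neq-1$, we can choose $\lambda$ with $\kappa=0$. In case (b), $z$ is then a sandwich, so this case does not occur. In case (c), $z$ is extremal, and two independent vectors $v$ give a hyperbolic pair.

Finally, let $\varepsilon=-1$. Then $a_0=0$, since $\dd a_0=0$. By \eqref{eq:E1} and our observation, $\delta$ determines $\Phi$, and hence all brackets. Choose $a$ to be a zero of the cubic form $c\mapsto\la c,\delta e_c\ra$. Adding an element of $U$ to $y$ changes neither $h$ nor this form, and we can achieve $\delta t=0$ in this way. The cocycle identity then gives $\delta e=\rho a$ and $\delta f\in kv$, so $\delta f=0$ by the choice of $a$. If $\rho=0$, then $\delta=0$ and $\Phi=0$, so $y$ is extremal. Otherwise, rescaling $v$ and $a$ gives $\rho=1$, which determines $L$.
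\end{proof}

\begin{corollary}\label{co:perfect}
If $L$ is non-degenerate and $L\not\cong\psl_3$, then $\dd U=U$, and $d(a,U)\neq0$ for all non-zero $a\in U$.
\end{corollary}
\begin{proof}
The space $(\dd U)^\perp$ is killed by $\dd$. Apply Lemma~\ref{le:null} if $\dim U\geq4$, and Proposition~\ref{pr:dim2} if $\dim U=2$.
\end{proof}

\begin{theorem}\label{th:class}
The non-degenerate simple Lie algebras having an extremal element are precisely those listed in Theorem~\ref{main:C}.
\end{theorem}
\begin{proof}
Let $L$ be such an algebra, and suppose that it has a hyperbolic pair $(x,y)$, with $X^2y=x$. Then $[h,y]=Y^2x\in ky$, so $y\in L_1$ and we can use $y$ in Notation~\ref{not:pure}. From $Y^2L\leq ky$, we get $a_0=0$, $\Phi=0$ and $\delta=0$. By \eqref{eq:gen}, $\dd=d(U,U)$. Hence $L$ is $\fsl_2$ or $\g(U)$, and it is on our list by Propositions~\ref{pr:sts} and~\ref{pr:dim2}.

Suppose now that $L$ has no hyperbolic pair. If $x$ and $x'$ are extremal, then so is $\exp(\lambda x)x'=x'+\lambda[x,x']$ for all $\lambda$. Passing to the limit, $[x,x']$ is extremal or zero. The extremal elements therefore span a nilpotent subalgebra, and we can choose an extremal $x$ that is not a bracket of two extremal elements. We claim that $\dim U=2$ for this $x$. Since $L\not\cong\fsl_2$, we have to exclude $\dim U\geq4$.

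Let $\dim U\geq4$ and let $0\neq a\in U$ with $d(a,a)=0$. Then $d(a,b)a=0$ for all $b$ by \eqref{eq:sts}. The operator $(\ad a)^2$ kills $x$, $y$, $h$ and $U$, maps $b^-$ to $\la b,a\ra a$, and maps $e\in\dd$ to $-\la a,c\ra x$, where $c=ea$. Note that $d(a,c)=0$. Suppose that $\la a,c\ra\neq0$, and choose $b\neq0$ orthogonal to $a$ and $c$. Then $d(a,b)c=\la a,c\ra b\neq0$ by \eqref{eq:sts}, whereas
\[ 0=[d(a,b),d(a,c)]=\la a,c\ra d(a,b). \]
This contradiction shows that $a$ is extremal. By Proposition~\ref{pr:sts}(ii) and the choice of $x$, we must have $d=\psi$, so $\dd=\mathfrak{sp}(U)$. The formulas of Notation~\ref{not:pure} show that $e_v\neq0$ is extremal whenever $\la v,\delta e_v\ra=0$. The zero set of this cubic form is too large to lie in a totally isotropic subspace, and two non-orthogonal zeros give a hyperbolic pair. This proves our claim. By Proposition~\ref{pr:dim2}, there is at most one $L$ without a hyperbolic pair.

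It remains to check that the listed algebras are non-degenerate; they all have an extremal element, at the top of their $5$-grading or filtration. A classical simple algebra is irreducible under its automorphism group, so the nilpotent subalgebra spanned by its sandwiches is zero. Next, let $\g(U)$ be $L(\varepsilon)$ or the Brown algebra. If it has a sandwich, then it has a homogeneous one. Its degree is not $\pm2$. It is not $\pm1$ either, since $(\ad a)^2y=d(a,a)=0$ implies $(\ad a)^2b^-=\la b,a\ra a$. In degree $0$, a sandwich kills $x$, so it is a sandwich of $\dd$. This is impossible for $L(\varepsilon)$, where $\dd\cong\fsl_2$, and then for the Brown algebra, where $\dd\cong L(1)$. Finally, the leading term of a sandwich of $L(-1,-1)$ would be a sandwich of $\mathfrak{sp}_4$. So $L(-1,-1)$ is non-degenerate. As it is not isomorphic to any $L(\varepsilon)$, it is the algebra without a hyperbolic pair.
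\end{proof}

\section{Descent for derivations of cube zero}\label{se:descent}

We now improve a derivation of cube zero, under the condition that the image of its square is nilpotent. We treat two situations at once.

\begin{assumption}\label{ass:descent}
One of the following holds.
\begin{enumerate}[label={\rm(\Roman*)}]
\item $L$ is any Lie algebra, and $\V$ is an abelian inner ideal of $L$.
\item $L$ is simple and has no non-zero derivation of square zero. We view $L$ inside $\Der L$ and set $\V=\{x\in\Der L\mid X^3=0\}$.
\end{enumerate}
\end{assumption}

\begin{definition}
For $0\neq x\in\V$, let $r(x)=\dim A(x)$ and $\nu(x)=\dim\,(A(x)+kx)/kx$. The \emph{size} of $x$ is $r(x)+\nu(x)$.
\end{definition}

Thus $\nu(x)$ is the codimension of $\{v\in L\mid X^2v\in kx\}$. Since $r-\nu\in\{0,1\}$, each of the conditions $r(y)<r(x)$ and $\nu(y)<\nu(x)$ implies that $y$ has smaller size than $x$.

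\begin{theorem}[Descent]\label{th:descent}
Let $x$ be a non-zero element of $\V$ of minimal size. If the Lie algebra $A(x)$ is nilpotent, then $A(x)\leq kx$.
\end{theorem}

We fix such an $x$ and use Notation~\ref{not:ACIK}. In situation (I), the new elements that we construct lie in $\V$ because $A\leq\V$ and $[\V,[\V,L]]\leq\V$. In situation (II), we use the next lemma, which holds for every $x\in\V$, and the fact that $\V$ is closed under commuting sums.

\begin{lemma}\label{le:cube}
In situation {\rm(II)}, let $z\in C$. If $Z^3(XL+C)=0$, or if $Z^2C=0$, then $Z^3=0$.
\end{lemma}
\begin{proof}
It suffices to show that the derivation $Z^3$ has square zero. In the first case, $XZ^3=0$, so $Z^3L\leq C$. In the second case, $Z^2$ maps $\ker X^j$ into $\ker X^{j-1}$.
\end{proof}

\subsection{Fixed vectors}

\begin{proposition}\label{pr:fixed}
The space $A^I=\{z\in A\mid[I,z]=0\}$ is contained in $kx$.
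\end{proposition}
\begin{proof}
Suppose not. Let $B$ be the space of all $y\in I$ with
\[ YL\leq K,\qquad YK\leq I,\qquad YI=0, \]
intersected with $\V$ in situation (I). Then $B\subseteq\V$, and $Y^2K=0$ for $y\in B$. By Lemma~\ref{le:basic}(ii), $A^I\leq B$.

Let $L'=\{f\in L\mid X^2f\in A^I\}$, so $[L',I]\leq K$ and $L'/K\cong A^I$. For $y\in B$ and $f\in L'$, the element $[y,f]$ stabilizes $K$ and $I$. It follows that $Y^2f\in B$. So each $f\in L'$ defines a quadratic map $y\mapsto Y^2f$ on $B$.

If $x\notin A$, take $f\in L'\setminus K$. Lemma~\ref{le:bezout}(i) gives $y\neq0$ with $Y^2f\in ky$, so $\nu(y)<r(x)=\nu(x)$. If $x\in A$, then $\dim L'/K\geq2$. Lemma~\ref{le:bezout}(iii) gives $y\neq0$ and $f\notin K$ with $Y^2f=0$, so $r(y)<r(x)$. Both conclusions contradict minimality.
\end{proof}

\begin{proposition}\label{pr:second}
The space $P=\{z\in A\mid[I,z]\leq kx\}$ is contained in $kx$.
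\end{proposition}
\begin{proof}
Suppose not. By Proposition~\ref{pr:fixed}, $[I,z]=kx$ for all $z\in P\setminus kx$, so $x\in A$. Choose $u$ with $X^2u=x$, let $h=Xu$, and grade $L$ by the generalized eigenspaces of $\ad h$. Then $x\in L_{-1}$, and we may take $u\in L_1$. The space $P$ is stable under $C$ and $h$. Any $h'\in XL$ with $Xh'=x$ lies in $h+I$, so it acts like $h$ on $P/kx$.

\emph{Step 1: the only eigenvalue of $h$ on $P/kx$ is $1$.}
Let $z+kx$ be an eigenvector, with eigenvalue $\lambda$. Choose $i=Xw\in I$ with $[z,i]=x$, taking $i\in A$ and $w\in XL$ if possible. Then $h'=Zw\in XL$ and $Xh'=x$. We claim that $[z,[h',i]]=x$. If $[z,A]=0$, this follows from Lemma~\ref{le:basic}(iii). Otherwise, $[w,i]\in C\cap XL=I$, so $[h',i]=i+[z,[w,i]]\in i+kx$. Now applying $\ad h'$ to $[z,i]=x$ gives $\lambda+1=-1$, so $\lambda=1$.

\emph{Step 2: computing $Z^2$.}
Fix $0\neq z\in P$ with $[h,z]=z$. Choose $u'\in L_0$ with $X^2u'=z$, and put $t=Xu'$ and $s=[z,t]$. Then $s=-X^2[u',t]\in A_0$. If $i\in I$ and $[i,z]=\kappa x$, then $[i,t]\in\kappa h+I$, so $[i,s]\in\kappa z-\kappa z+kx$. Hence $s\in P_0=0$.

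By Lemma~\ref{le:basic}(ii), $ZK\leq kh+I$. Thus $Z^2K\leq kz+kx$, so $Z^3K=0$ and $z\in\V$. Choose $w\in K_{-1}$ with $XZw=x$, and let $K'=K\cap\ker XZ$, so that $K=K'\oplus kw$. Then $Z^2K'\leq kx$, and comparing weights gives $Z^2w=-z$. Next, $XZu=-z$, so $Zu\in-t+C$ and $Z^2u\in P_0=0$. Finally, $XZu'=s=0$, so $Zu'\in C$ and $Z^2u'\in P_{-1}=kx$. Write $Z^2u'=\lambda^3x$ and put $y=z+\lambda x$. Then
\[ Y^2w=-y,\qquad Y^2u=\lambda y,\qquad Y^2u'=\lambda^2y. \]
If $Z^2K'=0$, then $Y^2K'=0$, so $\nu(y)\leq r(x)-2<\nu(x)$. Hence there is an $f\in K'\cap L_0$ with $Z^2f=x$.

\emph{Step 3: $I=A$ has dimension $3$.}
We have $Xf\in I_{-1}\leq A$, so $f=Xv+c$ with $v\in L_1$ and $c\in C_0$. Since $X^2Zv=XZf=0$, we get $Z^2v\in ZK\cap\ker Z\leq I$. Thus $Z^2Xv=0$, and $z'=Zc\in P_1$ satisfies $[z,z']=x$. In particular, $A$ is not abelian, so we are in situation (II).

We have $I=I'\oplus kz\oplus kz'$, where the centralizer $I'$ of $z$ and $z'$ is an ideal of $I$. Choose $t'\in XL\cap L_{-1}$ with $Xt'=z'$. Then $h'=[z,t']\in XL$ and $Xh'=x$. For $i\in I'$, we have $[i,t']\in I$, so $[i,h']=[z,[i,t']]\in kx$. By Lemma~\ref{le:basic}(iii), $I'\leq A$, so $I=A$ is nilpotent. If $I'\neq kx$, then $I'$ contains an element of $P\setminus kx$, contrary to Step~1. Hence $I=A=\la x,z,z'\ra$.

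By Lemma~\ref{le:basic}(iii), we now have $L_1=\la z,z',u\ra$ and $L_{-1}=\la x,t,t'\ra$, and the only other weight is $0$. The operator $X^2$ kills $[z,L_{-1}]$, $[z',L_{-1}]$ and $[u,x]$, and $X^2[u,t]=z-[h,z]=0$. By \eqref{eq:gen}, $X^2L_0$ is spanned by $X^2[u,t']$. This is absurd, because $X^2L_0=A_1$ contains $z$ and $z'$.
\end{proof}

\subsection{Eigenvectors of non-zero weight}
Suppose that Theorem~\ref{th:descent} fails. Since $A$ is nilpotent and $I/A$ is abelian, $I$ has a common eigenvector in the center of $A/(A\cap kx)$. Its weight $\mu\in I^*$ vanishes on $A$, and $\mu\neq0$ by Proposition~\ref{pr:second}.

\begin{notation}
Choose $i_0\in I$ with $\mu(i_0)=1$, and grade $L$ by the generalized eigenspaces of $T=\ad i_0$. They are stable under $X$. Choose $w\in K_0$ with $Xw=i_0$, so that $XW=WX+T$. Set
\[ K'=\{v\in K\mid\mu(Xv)=0\},\qquad J_\pm=\{z\in A\mid[i,z]=\pm\mu(i)z\text{ for all }i\in I\}. \]
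Then $K=K'\oplus kw$ and $XL+C\leq K'$. The spaces $J_\pm\leq L_{\pm1}$ centralize $A$. They are interchanged when we change the signs of $\mu$, $i_0$ and $w$.
\end{notation}

We can represent our eigenvector by some $z\in A_1$. Then $[i,z]\in\mu(i)z+kx$ for $i\in I$, and by the grading, the term in $kx$ can occur only for the component of $i$ in $I_{-1}=A_{-1}$. For any such $z$, we put
\[ t=Wz\in XL,\qquad s(z)=[z,t]=-Z^2w\in L_{-1}, \]
so $Xt=z$. If $h\in XL_0$ satisfies $Xh=x$, then $Th\in-i_0+A_0$ by Lemma~\ref{le:basic}(iii). Hence
\begin{equation}\label{eq:z'}
z'=[h,z]\in A_1\quad\text{satisfies}\quad Tz'=z'-z\quad\text{and}\quad[z,z']=0.
\end{equation}

\begin{lemma}
We have $J_+\neq0$.
\end{lemma}
\begin{proof}
Otherwise, $[z,a]=x$ for some $a\in A_{-1}$. Write $a=X^2u$ with $u\in L_{-1}$, and apply \eqref{eq:z'} to $h=XZu$. We have $ZK'\leq kh+I$, so $Z^2K'\leq\la x,z,z'\ra$ and $Z^3K'=0$. Hence $Z^3=0$.

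Let $v=u+Tu$. Then $XZv=Th\in-i_0+A_0$, so $Zv\in K$ and $XZ^2v=z$. Therefore $Z^2v\in t+A_1$, and $s(z)=Z^3v=0$.

Applying $W$ to $[z,a]=x$ gives $[t,a]+ZWa=-i_0$. Applying $Z$ to this gives $-z+Z^2Wa=z$. On the other hand, $Wa\in XL$ and $XZWa=[z,Ta]=-x$. So $ZWa\in-h+I_0$ and $Z^2Wa\in z'+kz$. It follows that $z'\in kz$, contrary to \eqref{eq:z'}.
\end{proof}

For $z\in J_\pm$, we have $ZK'\leq I$ and $Z^2K'\leq kz$. So $Z^3K'=0$ and $z\in\V$.

\begin{lemma}\label{le:s}
We have $Z^2w\neq0$ and $\mu(ZK')=0$ for all non-zero $z\in J_\pm$.
\end{lemma}
\begin{proof}
By symmetry, let $z\in J_+$. Suppose that $s(z)=0$. Then $Z^2K\leq kz$. Moreover, $ZWt=[-t,t]+Ws(z)=0$, while $X^2Wt=2z$. Hence $\nu(z)\leq r(x)-1$, and minimality forces $x\in A$.

Choose $u\in L_0$ with $X^2u=x$, and apply \eqref{eq:z'} to $h=Xu$. Comparing images under $X$, we find
\[ Zu\equiv-Wz'-t,\qquad[h,t]\equiv Wz'+2t\pmod{A_1}. \]
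So $0=[h,s(z)]=[z',t]+ZWz'$. We also have $0=W[z,z']=[t,z']+ZWz'$. Adding these gives $ZWz'=0$, so $Z^2u=0$. Thus $\nu(z)\leq r(x)-2$, a contradiction.

For the second claim, only the component $K_{-1}=XL_{-1}$ of $K'$ matters. Let $v\in L_{-1}$ and $\kappa=\mu(ZXv)$. Then $XZ^2v=-\kappa z$, so $Z^2v\in-\kappa t+A_1$ and $0=Z^3v=-\kappa s(z)$.
\end{proof}

Consider the abelian subalgebra $E=kx\oplus J_+\oplus J_-\subseteq\V$. By Lemma~\ref{le:s},
\begin{equation}\label{eq:EK}
YY'K'=0\quad\text{for all }y,y'\in E.
\end{equation}

\begin{lemma}
The space $E$ is closed under the commutative product $y\circ y'=YY'w$.
\end{lemma}
\begin{proof}
We have $x\circ y=-Ty$. Let $z\in J_\epsilon$ and $z'\in J_{\epsilon'}$. Then $e=z\circ z'$ lies in $I$ by Lemma~\ref{le:basic}(ii). Since $[I,w]\leq K'$, it follows from \eqref{eq:EK} that $[i,e]=(\epsilon+\epsilon')\mu(i)e$ for $i\in I$. If $\epsilon=\epsilon'$, then $e\in I_{-\epsilon}\leq A$, so $e\in J_{-\epsilon}$.

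Now let $z\in J_+$ and $z'\in J_-$, so $[e,I]=0$ and hence $[e,L]\leq K$. Write $Zw=Xu$. Then $X^2u=-z$ and $e=X[z',u]$. For $v\in K$ and $i=Xv$, we have
\[ [e,v]=X[[z',u],v]+\bigl[z',[i,u]-\mu(i)u\bigr], \]
and $[i,u]-\mu(i)u\in K$. By Lemma~\ref{le:basic}(ii), $[e,K]\leq C\cap XL=I$.

So each $y=e+\lambda x$ lies in $\V$ and satisfies $Y^2K=0$ and $Y^2L\leq I$. In particular, $Y^2$ induces a map $L_1/K_1\to A_1$. Its determinant is a non-constant polynomial in $\lambda$, because $X^2$ induces a bijection and $A_1\neq0$. At a root, we get $r(y)<r(x)$, unless $y=0$. Hence $e\in kx$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:descent}]
By Lemma~\ref{le:bezout}(ii), there is a $y=\lambda x+z_++z_-\notin kx$, with $z_\pm\in J_\pm$, such that $y\circ y=\tau y$ for some $\tau\in k$. Both $z_+$ and $z_-$ are non-zero. Indeed, if $z_-=0$, then $y\circ y$ has the component $z_+\circ z_+\neq0$ in $J_-$, and similarly if $z_+=0$.

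For $v\in E$, we have $YWv=-y\circ v$ and $Y^2Wv=0$. Expanding $Y^2[w,Wv]$ gives
\[ Y^2W^2v=2y\circ(y\circ v)-(y\circ y)\circ v. \]
For $v=y$, this equals $\tau^2y$. The product $\circ$ respects the grading, so $T$ is a derivation of it, and $2y\circ Ty=\tau Ty$. Hence the expression vanishes for $v=Ty$. Together with \eqref{eq:EK}, this shows that $Y^2$ maps $K$, $W^2y$ and $W^2Ty$ into $ky$.

Since $X^2W^2v=2T^2v$ for $v\in E$, the vectors $W^2y$ and $W^2Ty$ are independent modulo $K$. So $\nu(y)\leq r(x)-2<\nu(x)$, which is the final contradiction.
\end{proof}

\begin{corollary}\label{co:inner}
Every non-zero abelian inner ideal of a Lie algebra $L$ contains an extremal element of $L$. In particular, $L$ has an extremal element if it has a non-zero derivation of square zero.
\end{corollary}
\begin{proof}
In situation (I), $A(x)$ is abelian. Apply Theorem~\ref{th:descent} and Lemma~\ref{le:sq}.
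\end{proof}

\section{Toral elements --- reaching a nilpotent image}\label{se:toral}

We will prove the following statement by induction on $\dim M$.
\begin{itemize}
\item[$(*)$] \emph{Let $M$ be a Lie algebra with center $\z$, where $\dim\z\leq1$ and $M\neq\z$. Then $M/\z$ has a sandwich, or $M$ has a pure extremal element.}
\end{itemize}

\begin{assumption}\label{ass:ind}
In this section, $L$ and $\V$ are as in Assumption~\ref{ass:descent}(II), and $(*)$ holds in all dimensions less than $\dim L$.
\end{assumption}

\begin{theorem}\label{th:nilp}
If $x\in\V\setminus\{0\}$ has minimal size, then $A(x)$ is nilpotent.
\end{theorem}

The idea is that $X$ acts freely on the non-zero weight spaces of a non-nilpotent element of $A(x)$. No operator of cube zero has a square of larger rank there, so we only have to improve $x$ on the zero weight space.

Let $\mathcal T$ be the set of non-zero toral elements of $\Der L$ that commute with some non-zero element of $\V$. Suppose that the theorem fails for $x$, and let $a\in A(x)$ be not ad-nilpotent. A non-zero toral element $h$ in the torus generated by $a_s$ commutes with $x$ and $a$. So $h\in\mathcal T$, and $[h,L]$ is a free $k[X]/(X^3)$-module by Lemma~\ref{le:basic}(iv). Since $a\notin kx$, we get $\nu(x)\geq1+\frac13\dim[h,L]$. Put
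\[ \omega=\tfrac13\min\{\dim[h,L]\mid h\in\mathcal T\}. \]
An element of minimal size also minimizes $\nu$, so
\begin{equation}\label{eq:low}
\nu(y)\geq\omega+1\quad\text{for all non-zero }y\in\V.
\end{equation}
The rest of this section refutes \eqref{eq:low}. We discard the original $x$.

\begin{notation}
Fix $h\in\mathcal T$ with $\dim[h,L]=3\omega$. Let $L_{-1},L_0,L_1$ be its eigenspaces, let $\g_0$ be its centralizer in $\Der L$, and let $\mathfrak c=\{D\in\g_0\mid DL_0=0\}$. Both $L_1$ and $L_{-1}$ are non-zero, since otherwise one of them would be a non-zero abelian ideal.
\end{notation}

\begin{lemma}\label{le:x}
We have $\mathfrak c=kh$. There is a non-zero $x\in\V\cap\g_0$ such that $L_1$ and $L_{-1}$ are free over $k[X]/(X^3)$ and $X^2L_0=ke$ for some $e\in h+kx$.
\end{lemma}
\begin{proof}
For $y\in\V\cap\g_0$, the rank of $Y^2$ on $L_{-1}+L_1$ is at most $\omega$, with equality only if this module is free. By \eqref{eq:low}, $\mathfrak c\cap\V=0$. So $\mathfrak c$ is a torus, and being an ideal of $\g_0$, it is central in $\g_0$. Each non-zero toral $t\in\mathfrak c$ therefore lies in $\mathcal T$, and $[t,L]=L_{-1}+L_1$ by the choice of $h$. If $\dim\mathfrak c\geq2$, then any weight of $\mathfrak c$ on $L_1$ would vanish on some such $t$. Hence $\mathfrak c=kh$.

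The center of $L_0$ lies in $\mathfrak c$. It is not all of $L_0$, since otherwise $\g_0=\mathfrak c$, contrary to $h\in\mathcal T$. By $(*)$, there is a non-central $\tilde x\in L_0$ such that $(\ad\tilde x)^2L_0$ lies in $kh$ or in $k\tilde x$. Then $\tilde x^3\in\mathfrak c$, say $\tilde x^3=\lambda^3h$, and $x=\tilde x-\lambda h$ is a non-zero element of $\V\cap\g_0$. The remaining claims follow from $\nu(x)\geq\omega+1$.
\end{proof}

We use Notation~\ref{not:ACIK} for this $x$. Thus $A=A_{-1}\oplus ke\oplus A_1$, where $e$ acts as $\pm1$ on $A_{\pm1}=C_{\pm1}$. We put $n_\pm=\dim A_{\pm1}$, so $\omega=n_++n_-$. Choose $u\in L_0$ with $X^2u=e$.

\begin{lemma}\label{le:bound}
Let $0\neq z\in A_1\cap\V$. Then
\begin{align}
\nu(z)&\leq\dim ZL_0-1+\dim Z^2L_1\label{eq:b1}\\
&\leq\dim(ZL_0\cap A_1)+\dim[I_0,z]+\dim Z^2L_1.\label{eq:b2}
\end{align}
The inequality \eqref{eq:b1} is strict unless $Z^2L_{-1}+kz=ZL_0\cap\ker Z$.
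\end{lemma}
\begin{proof}
Since $z=-Ze$, we have $Z^2L_{-1}+kz\leq ZL_0\cap\ker Z$. The latter space has dimension $\dim ZL_0-\dim Z^2L_0$. This gives \eqref{eq:b1} and the last claim. For \eqref{eq:b2}, note that $XZL_0=Z(I_0+kXu)$.
\end{proof}

\begin{lemma}\label{le:N}
Let $N_{\pm1}=\{n\in A_{\pm1}\mid[n,A_{\mp1}]=0\}$. Then $N=N_{-1}+N_1$ is a nilpotent ideal of $C$, and one of the following holds:
\begin{enumerate}
\item $N=A_{-1}+A_1$;
\item $N\neq0$, $\dim A_1/N_1=1$, $n_+=n_-$, and the center of $N$ meets $A_1$;
\item $N=0$, and $A$ is isomorphic to $\fsl_2$ or $\psl_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $[a,b]=\pi(a,b)e$ for $a\in A_1$ and $b\in A_{-1}$. For $a,a'\in A_1$, the Jacobi identity gives
\begin{equation}\label{eq:pi}
[[a,a'],b]=\pi(a,b)a'-\pi(a',b)a.
\end{equation}
Taking $b=[a,a']$, we see that $\theta(a,a',a'')=\pi(a'',[a,a'])$ is alternating. Hence $[N_1,A_1]\leq N_{-1}$. The same holds with signs reversed, so $N$ is an ideal of $C=A_{-1}+C_0+A_1$. Since $[N_1,N_{-1}]=0$, it is nilpotent of class at most $2$.

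Let $q$ be the rank of $\pi$. If $q=0$, we have (i). Let $q\geq1$ and $\pi(a,b)=1$. By \eqref{eq:pi} and its mirror image, $\ad a\colon N_1\to N_{-1}$ and $\ad b\colon N_{-1}\to N_1$ are injective, and both preserve the center of $N$. For $q=1$, we obtain (ii) or $A\cong\fsl_2$.

Let $q\geq2$. By \eqref{eq:pi}, the bracket $\bigwedge^2(A_1/N_1)\to A_{-1}/N_{-1}$ is injective. So $q\leq3$ and $\theta\neq0$, which forces $q=3$. We can then take $b\in[A_1,A_1]$, which centralizes $N_{-1}$. Hence $N=0$. Now $\theta$ and \eqref{eq:pi} determine $A$ up to isomorphism, and $\psl_3$ has a grading of this kind.
\end{proof}

\begin{proposition}\label{pr:N0}
We have $N=0$.
\end{proposition}
\begin{proof}
We first describe the action of $I_0$. We have $[I_0,I_0]\leq ke$ and $[I_0,e]=0$. For $i\in I_0$, the operator $\ad i$ commutes with $X$ and is nilpotent on $C_0$, so it is nilpotent on $L_0$. Hence $i_s\in\mathfrak c=kh$. Cubing is additive on a restricted algebra of class at most $2$, so the nilpotent elements of $I_0$ form a hyperplane $H$, with $I_0=ke\oplus H$.

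The bracket defines an alternating form $H\times H\to ke$, say of rank $2m$. Let $\Lambda\leq H$ be a maximal isotropic subspace. The irreducible $I_0$-subquotients of $A_{\pm1}$ are the usual modules of a Heisenberg algebra: they have dimension $3^m$, and $\Lambda$ has one-dimensional coinvariants on each of them. Thus
\begin{equation}\label{eq:heis}
n_-\geq3^m\quad\text{and}\quad\dim A_{-1}/[\Lambda,A_{-1}]\leq n_-/3^m.
\end{equation}

Suppose that $N\neq0$. Changing the signs of $h$ and $e$ if necessary, we can choose $0\neq z\in A_1$ in the center of $N$ with $[\Lambda,z]=0$. The centralizer of $z$ in $I_0$ is a subalgebra contained in $H$, so it equals $\Lambda$. Hence $\dim[I_0,z]=m+1$. Since $Z^2C=0$, we have $z\in\V$ by Lemma~\ref{le:cube}. Since $ZA_{-1}=0$, there is a well-defined map
\[ \beta\colon A_{-1}\to I_0,\qquad\beta(Xt)=Zt\quad(t\in K_{-1}=XL_{-1}), \]
and it commutes with the action of $\Lambda$.

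\emph{Case {\rm(i)} of Lemma~\ref{le:N}.}
Here $ZL_1\leq K_{-1}$, so $Z^2L_1\leq\beta(A_{-1})\cap\Lambda$. As $\beta$ maps $[\Lambda,A_{-1}]$ into $ke$ and $\Lambda\cap ke=0$, \eqref{eq:heis} gives $\dim Z^2L_1\leq n_-/3^m$. By \eqref{eq:b2},
\[ \nu(z)\leq n_++m+1+n_-/3^m. \]
If $m\geq1$, the right hand side is at most $\omega$, because $n_--n_-/3^m\geq3^m-1\geq m+1$. By \eqref{eq:low}, we thus have $m=0$, and all our inequalities are equalities. In particular, $\beta$ is injective and its image lies in $\Lambda$.

Let $t=ZXu$. Since $\beta(XZ^2u)=Z^3u=0$, we get $Zt=0$. By Lemma~\ref{le:bound}, $t\in Z^2L_{-1}+kz$. This is impossible, because $XZ^2L_{-1}=Z\beta(A_{-1})=0$, whereas $Xt=-z$.

\emph{Case {\rm(ii)} of Lemma~\ref{le:N}.}
The $I_0$-module $A_1/N_1$ has dimension $1$, so $m=0$ and $I_0$ is abelian. Suppose that $v\in L_0$ and $Zv\in A_1$. Then $i=Xv$ and $X^2v\in ke$ commute with $z$, so $v\in K$ and $i\in\Lambda$. For $f\in A_{-1}$, we get
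\[ [f,Zv]=Z[f,v]=\beta([f,i])=[\beta(f),i]=0. \]
Hence $ZL_0\cap A_1\leq N_1$.

Next, if $t\in L_1$ and $Xt\in N_1$, then $Zt\in A_{-1}$, so $Z^2t=0$. These $t$ form a subspace of $K_1$ of dimension $2n_+-1$. Moreover, $Z^2$ kills $Zu\notin K_1$. So $\dim Z^2L_1\leq n_+$, and \eqref{eq:b2} gives $\nu(z)\leq(n_+-1)+1+n_+=\omega$. This contradicts \eqref{eq:low}.
\end{proof}

We are left with the case where $A$ is $\fsl_2$ or $\psl_3$, so $\omega$ is $2$ or $6$.

\begin{lemma}\label{le:kX}
A derivation $D$ of $L$ that commutes with $X$ and kills $A$ is a multiple of $X$.
\end{lemma}
\begin{proof}
Let $I'\leq L_0$ be the centralizer of $A$ in $I$. We have $X^2D=0$, so $XDL\leq I$, and $XDK=DI\leq I'$. Thus $XD$ induces a homomorphism of $A$-modules $A\cong L/K\to I/I'$. Since $A$ is perfect, its image lies in $(A\oplus I')/I'$. By Schur's lemma, $Y=D-\lambda X$ satisfies $XYL\leq I'$ for some $\lambda$.

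As $Y$ kills $e$, it preserves the grading. Hence $YL_{\pm1}\leq A_{\pm1}$, so $Y^2L_{\pm1}=0$, and $Y^2L_0\leq ke$ by \eqref{eq:gen}. Therefore $Y^3=0$ and $Y^2$ has rank at most $1$. By \eqref{eq:low}, $Y=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nilp}]
If $z\in A$ is ad-nilpotent on $A$, then $Z^3A=0$. By Lemma~\ref{le:kX}, $Z^3=\chi(z)X$, where $\chi$ is the restriction of a cubic form on $A$. So every closed set of positive dimension in $\mathbb P(A)$ consisting of such points contains a point $kz$ with $z\in\V$.

For any such $z$, we may replace $e$ by an element of $A$ with $[e,z]=z$, and the $L_i$ by the generalized eigenspaces of the new $e$. Then $A_0=ke$ and $\dim A_1=\omega/2$ still hold, and so do Lemma~\ref{le:bound} and the freeness of $L_1$, by Lemma~\ref{le:basic}(iv).

If $A\cong\fsl_2$, take $z\in\V$ on the nilpotent conic. Since $Z^2$ kills $ZL_0$, \eqref{eq:b1} gives $\nu(z)\leq\dim L_1-1=2=\omega$, contrary to \eqref{eq:low}.

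Let $A\cong\psl_3$. On $\tilde A=XL/A$, define $\{t,t'\}=[Xt,t']$. This is alternating, because $[Xt,t]=-X^2[v,t]$ for $t=Xv$, and each $\{t,\cdot\}$ is a derivation. So $X\colon\tilde A\to A$ is a central extension with kernel $I/A$. Let $\Pi\leq\Out A$ be spanned by the components of its class, and let $\mathfrak i$ be the image of $I$ in $\Out A$.

The algebra $\mathfrak i$ is abelian. It centralizes $\Pi$, because $I$ acts on $\tilde A$ by derivations that kill $I/A$. If $\mathfrak i=0$, then $I\leq A+kx$ by Lemma~\ref{le:kX}, so $\dim\Pi\leq1$. In any case, $\mathfrak i+\Pi$ centralizes a non-zero element of $\Out A$. By Lemma~\ref{le:psl}(ii), there is an isotropic $z\in A\cap\V$ with $\mathfrak i+\Pi\leq\p(z)$. We pass to the grading adapted to $z$.

From $\mathfrak i\leq\p(z)$, we get $[I_0,z]=[A_0,z]=kz$. By Lemma~\ref{le:psl}(iii), $z$ has an extremal lift $\tilde z\in\tilde A$. For $t\in K_1=XL_1$, the class of $Z^2t$ in $\tilde A$ is therefore a multiple of $\tilde z$. Its image under $X$ lies in $kz\cap L_0=0$. Hence $Z^2t\in ke\cap\ker Z=0$. So $Z^2$ kills the $7$-dimensional subspace $K_1+kZu$ of the $9$-dimensional space $L_1$. By \eqref{eq:b2}, $\nu(z)\leq3+1+2=\omega$, again contrary to \eqref{eq:low}.
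\end{proof}

\section{Existence of extremal elements}\label{se:end}

To close the induction, we pass from simple algebras to arbitrary ones.

\begin{lemma}\label{le:ideal}
Every ideal $J$ of a non-degenerate Lie algebra $M$ is non-degenerate. The minimal ideals of $M$ are simple.
\end{lemma}
\begin{proof}
The algebra $M$ has no non-zero abelian ideals, so $J$ has trivial center. Suppose that $c$ is a sandwich of $J$. Let $B$ be the space of all $b\in J$ such that $\ad_Jb$ has its image in $[c,J]$ and kills $\ker\ad_Jc$. Then $c\in B$, and any product of two operators $\ad_Jb$ is zero. It follows that $B$ is an abelian inner ideal of $M$.

By Corollary~\ref{co:inner}, $B$ contains an extremal element $x$ of $M$, which is pure. If $X^2v=x$, then $[Xv,v]\in J$ and $X^2[Xv,v]=x$. This contradicts $X^2J=0$.

In particular, a minimal ideal of $J$ is perfect, hence stable under all derivations of $J$. If $J$ is a minimal ideal of $M$, it is therefore simple.
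\end{proof}

\begin{proposition}\label{pr:lift}
Let $M$ and $\z$ be as in $(*)$. Suppose that $\bar M=M/\z$ is non-degenerate and that each of its minimal ideals has an extremal element. Then $M$ has a pure extremal element.
\end{proposition}
\begin{proof}
Let $S$ be a minimal ideal of $\bar M$, with preimage $\tilde S$. By Lemma~\ref{le:ideal}, $S$ is simple and non-degenerate.

Suppose that $S\not\cong\psl_3$, and apply Notation~\ref{not:pure} to $S$. A lift of $h$ grades $M$, and we can identify $M_{\pm1}$ with $S_{\pm1}$. Then $X^2M_1=kx$. Next, $X^2M_{-1}=[x,U]$ is central, so $[x,eb]=[e,[x,b]]=0$ for $e\in\dd$ and $b\in U$. By Corollary~\ref{co:perfect}, $X^2M_{-1}=0$. Finally, let $v\in M_0$ and write $Xv=a^-+\kappa x$. Applying $\ad v$ to $[x,b]=0$, we get $[a^-,b]=X[v,b]\in kh$ in $S$. So $d(a,U)=0$, and $a=0$ by Corollary~\ref{co:perfect}. Hence $X^2M_0=0$, and $x$ is pure extremal in $M$.

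Suppose that $S\cong\psl_3$. Let $\mathfrak o$ be the image of $M$ in $\Out S$, and let $\varpi\in\Out S$ be the class of $\tilde S$. It is centralized by $\mathfrak o$. If $\mathfrak o+k\varpi\neq\Out S$, then by Lemma~\ref{le:psl}(i) and (iii), there is a pure extremal element $x$ of $\tilde S$ such that
\[ M=\tilde S+\{v\in M\mid[x,v]\in kx+\z\}. \]
So $x$ is extremal in $M$.

We may thus assume that all minimal ideals $S_1,\dots,S_n$ are isomorphic to $\psl_3$ and have $\varpi=0$ and $\mathfrak o=\Out S_j$. They lift isomorphically to ideals of $M$; let $J$ be the sum of these. Then $M/(J+\z)$ is a subdirect product of the simple algebras $\Out S_j$, so it is a direct sum of copies of $\psl_3$. The previous paragraph, applied to one summand, gives a pure extremal element $y$ of $M/J$.

The image of $y$ in each $\Out S_j$ is zero or isotropic. By Lemma~\ref{le:psl}(iv), $y$ has a lift $x\in M$ that acts on each $S_j$ as zero or as an outer extremal element of $\Der S_j$. For $v\in M$, choose $\lambda$ with $X^2v-\lambda x\in J$. This element acts on $S_j$ by an inner derivation that is a multiple of the action of $x$. So it acts as zero on every $S_j$, and $X^2v=\lambda x$.
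\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:A}]
We prove $(*)$ by induction on $\dim M$. If $M$ is not simple and $M/\z$ is non-degenerate, then the minimal ideals of $M/\z$ are simple and of smaller dimension than $M$. So Proposition~\ref{pr:lift} applies.

Let $M=L$ be simple. By Corollary~\ref{co:inner}, we may assume that $L$ has no non-zero derivation of square zero, so Assumption~\ref{ass:ind} holds. Since $\Der L$ is not a torus, $\V\neq\{0\}$. Choose $x\in\V\setminus\{0\}$ of minimal size. By Theorems~\ref{th:nilp} and~\ref{th:descent}, $0\neq X^2L\leq kx$. Hence $x$ lies in $L$ and is pure extremal. This proves $(*)$.

Now $(*)$ gives Theorem~\ref{main:A} for algebras with trivial center. In the other algebras, any non-zero central element is extremal.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main:B} and~\ref{main:C}]
Let $L$ be simple. By Theorem~\ref{main:A}, it has an extremal element $x$. Since $X\neq0$, the homomorphism $\lambda\mapsto\exp(\lambda x)$ is injective, which proves Theorem~\ref{main:B}. Theorem~\ref{main:C} follows from Theorem~\ref{th:class}.
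\end{proof}

\end{document}
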